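# Flat tori are not determined by their marked length spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge118$ we construct a non-flat $C^\infty$ Riemannian metric on $\mathbb T^n$ in which the shortest closed curve in each class $h\in\mathbb Z^n$ has length exactly $|h|$. Its stable norm is Euclidean and Mather's $\beta$-function is quadratic, but its geodesic flow is not $C^0$-integrable. The same construction gives negative answers to two problems of Mather: the stable norm of a $C^\infty$ metric can have a corner at a totally irrational class, and the quotient Aubry set of a $C^\infty$ Lagrangian can contain an arc.

## 1. Introduction

Boyland and Golé [BG] study which features of a model geodesic flow are shared by the action minimizers of a general Lagrangian system. On the torus the model is a flat metric, and the minimizers are governed by Mather's function $\beta$. For a Riemannian metric, $\beta$ is half the square of the stable norm. The examples in [BG], including Hedlund's network of tubes in $\mathbb T^3$, show how far $\beta$ can be from that of the model. We consider the converse question: *if the minimal lengths are exactly those of a flat metric, must the metric be flat?*

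The best previous results all point towards rigidity.

* Bangert [Ba] proved that the answer is yes on $\mathbb T^2$.
* Burago and Ivanov [BI2] proved that a metric on $\mathbb T^n$ with the same stable norm and the same volume as a flat metric is flat.
* Marques, Neves and Sun [MNS] proved that a metric smoothly close to a flat metric, with the same stable norm, is flat. They state two open problems: whether closeness can be dropped, and whether flat metrics are determined by their marked length spectrum when $n>2$.
* Massart and Sorrentino [MS] proved that a Tonelli Lagrangian on $\mathbb T^2$ with differentiable $\beta$ is $C^0$-integrable. They asked whether regularity of $\beta$ implies integrability in general.

Non-rigidity was known for the codimension-one stable norm [MNS, Ng], which is a different invariant.

Throughout, $M$ is a closed connected orientable manifold with $\dim M\ge118$, and $\Gamma=H_1(M;\mathbb Z)/\text{torsion}$.

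**Theorem A.** *Let $\|\cdot\|_0$ be a Euclidean norm on $H_1(M;\mathbb R)$ whose square is rational on $\Gamma$. There is a $C^\infty$ metric on $M$ in which the shortest closed curve representing each $h\in\Gamma$ has length $\|h\|_0$. The metric can be increased arbitrarily on a nonempty open set without losing this property.*

*In particular, for $n\ge118$, every flat metric on $\mathbb T^n$ with rational Gram matrix shares its marked length spectrum with non-flat $C^\infty$ metrics of arbitrarily large volume.*

These non-flat tori have conjugate points [BI1], so they are not $C^0$-integrable [AABZ], although $\beta=\frac12\|\cdot\|_0^2$. Thus the questions above have negative answers.

Call a class *totally irrational* if its coordinates in a basis of $\Gamma$ are independent over $\mathbb Q$. Burago, Ivanov and Kleiner [BIK] found metrics of finite smoothness whose stable norm is not differentiable at such a class. Mather [Ma1] asked whether $C^\infty$ smoothness restores differentiability.

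**Theorem B.** *If $b_1(M)\ge2$, then $M$ has a $C^\infty$ metric whose stable norm is not differentiable at some totally irrational class.*

Mather [Ma2] also asked whether the quotient Aubry set of a $C^\infty$ Tonelli Lagrangian is totally disconnected, and gave counterexamples of finite smoothness. The answer is yes in dimension at most three and for mechanical Lagrangians; see [FFR, So].

**Theorem C.** *There is a $C^\infty$ Tonelli Lagrangian on $M$ whose quotient Aubry set contains an arc.*

The bound 118 is not optimized. We do not settle lower dimensions, analytic metrics, or arbitrary real Gram matrices.

**The idea.** Suppose a clock displays the prices $(l+\frac12)/N$, $0\le l<N$, in some order. At each tick one may buy a unit step in each coordinate direction at the current price. The cheapest way to buy $h\in\mathbb Z^n$ with $|h|\le N$ costs $|h|^2/2N$. One clock serves all directions, so this device has dimension independent of $n$. A flat five-dimensional factor and Lagrange's four-square theorem then supply the square root.

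The difficulty is that a curve can cheat by displacing the clock, for a linear gain and a quadratic cost. We prevent this by writing the state in digits on the disks of a Tower of Hanoi. The $j$-th disk is never covered by more than $j$ others, and it is inspected every $2^{j+1}$ steps. With a large enough radix, corrupting a digit costs more than it gains.

The tubes come from Hedlund's example and its extension in [BB]. Encoding stacks by affine maps is due to Moore [Mo]. The storage scheme is in the spirit of Hennie–Stearns [HS] and of aperiodic Turing machines [BCN]. The carries are wreath recursions, as in the theory of self-similar groups, and the clock is a van der Corput sequence.

## 2. A machine that is expensive to corrupt

### 2.1 The rules

Fix $\gamma=49/50$. A *digit system* consists of:

* a metric space $\Omega$ with a base point $o$;
* a finite set $\mathcal D$ of maps $\Omega\to\Omega$, called *digits*, with Lipschitz constants at most $\nu<1$;
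* a finite set of *commands*, each with an associated map $b:\Omega\to\Omega$.

Let $\Omega_0$ be a ball about $o$ that every digit maps into itself. The system is *tame* if some odd integer $\lambda\ge23$ satisfies
$$\Big(\frac{\lambda-1}{2}\Big)^{37}\ge9|\mathcal D|,\qquad 4\lambda^2\nu^\gamma<1.\tag{1}$$
Since $36/37<\gamma$, a family of systems with
$$|\mathcal D|=O(Q^{18}),\qquad \nu=O(1/Q)\tag{2}$$
is tame for large $Q$. In Sections 2 and 3 we fix a tame system.

The machine has three pegs, indexed by $\mathbb Z/3$, each holding an infinite stack of disks. Each disk has a *label*, consisting of a digit, a *sign* in $\{-1,0,1\}$, and one of the flags *leave*, *join*, *end*. The flag *end* is allowed only when the digit is a constant map. There are twelve control states, $(p,*)$ and $(p,e)$, where $p$ is a peg and $e$ is a sign.

* In state $(p,*)$ the machine makes a *small step*. It chooses a command, with map $b$. The digit $\psi$ of the top disk of peg $p$ is replaced by $b\psi$, which must belong to $\mathcal D$. That disk moves to peg $p+1$. The new state is $(p+1,e)$, where $e$ is the sign written on the disk by the rule below.
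* In state $(p,e)$ the machine makes a *large step* of direction $e$. If $e\ne0$, the top disk of peg $p+e$ moves to peg $p+2e$. If $e=0$, the step is *idle*. The new state is $(p,*)$.

A disk moving in direction $\delta=\pm1$ is updated according to its flag.

* *Leave:* its sign becomes $-\delta$ and its flag becomes *join*.
* *Join:* it copies the sign of the disk on which it lands, and its flag becomes *leave*. In addition, the digits $\psi_1,\psi_2$ of the upper and lower disk may be replaced by any $\psi_1',\psi_2'$ that give legal labels and satisfy $\psi_1'\psi_2'=\psi_1\psi_2$. This is a *carry*.
* *End:* its sign becomes $0$.

A non-idle step *touches* two disks: the moving one and the one on which it lands. An *instruction* is the complete record of one legal step, including the state, the command, and the labels read and written. There are finitely many instructions. An infinite execution of the rules, beginning with a small step, is an *exact run*.

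### 2.2 The affine model

Use the sup norm. Assign distinct vectors $\mathbf n_a\in\{1,3,\dots,\lambda-2\}^{37}$ to the labels $a$, and set
$$\phi_a(x)=(x+\mathbf n_a)/\lambda,\qquad K_a=\phi_a([0,1]^{37}).$$
Distinct cubes $K_a$ are at least $1/\lambda$ apart. Choose disjoint closed intervals $I_i\subset(0,1)$ of length at most $1/2$, one for each instruction $i$. Choose boxes $J_s\subset[0,1]^{\dim M-117}$, one for each control state $s$, at mutual distance at least $1/\lambda$. Write
$$x=(x^0,x^1,x^2,x^+,x^-)\in([0,1]^{37})^3\times[0,1]\times[0,1]^{\dim M-117}.$$

Suppose instruction $i$ changes the state from $s$ to $s'$. Suppose it moves a disk from peg $p$ to peg $p'$, reading labels $a_1,a_2$ and writing $a_1',a_2'$ on the moving and the lower disk. Let $B_i$ be the box defined by
$$x^p\in K_{a_1},\quad x^{p'}\in K_{a_2},\quad x^+\in I_i,\quad x^-\in J_s.$$
Define an affine map $f_i$ on the peg coordinates by
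$$x^p\mapsto\phi_{a_1}^{-1}x^p,\qquad x^{p'}\mapsto\phi_{a_1'}\phi_{a_2'}\phi_{a_2}^{-1}x^{p'},$$
leaving the third one fixed. On $x^+$ it is the increasing affine map of $I_i$ onto $[0,1]$. On $x^-$ it is a homothety of ratio in $(0,1/2]$ from $J_s$ into the interior of $J_{s'}$, with disjoint images for different $i$. For idle instructions, omit the conditions and changes on the pegs.

The boxes $B_i$ are disjoint, and so are the boxes $f_iB_i$. Each $f_i$ extends to an orientation-preserving affine automorphism of Euclidean space.

Every exact run $(i_t)$ gives an orbit $x_{t+1}=f_{i_t}x_t$. A stack with labels $a_1,a_2,\dots$ is encoded by $\lim\phi_{a_1}\cdots\phi_{a_k}(0)$. The future instructions determine $x^+$, and we start $x^-$ in one of the homothetic images above. All these orbits lie in one compact subset of the interior of $\bigcup B_i$. For a periodic run the orbit can be chosen periodic.

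A *noisy run* is any sequence $(i_t,x_t)_{1\le t\le T}$ with $x_t\in B_{i_t}$. Its errors are
$$\rho_t=|x_{t+1}-f_{i_t}x_t|\qquad(1\le t<T).$$
Its instructions still move individual disks between three infinite stacks. However, a state or label that is read need not be the one last written. The state is read correctly at time $t+1$ whenever $\rho_t<1/\lambda$.

**Lemma 1.** *Suppose a disk is touched at times $s<t$, is not touched in between, and is covered in between by at most $j$ disks. If $\sum_{s\le r<t}\rho_r<\lambda^{-j-1}$, then the label read at $t$ is the label written at $s$.*

*Proof.* Use induction on $t-s$. The disks above the given one arrived at time $s$ or later. By induction, their labels are read correctly at times in $(s,t)$ while they lie above it.

Let $p$ be the peg and $a_1,\dots,a_k$ the current labels of the covering disks. Consider the point $(\phi_{a_1}\cdots\phi_{a_k})^{-1}x^p$. Just after $f_{i_s}$ is applied, it lies in the cube of the written label. The maps $f_{i_r}$, $s<r<t$, do not change it, and the error at time $r$ changes it by at most $\lambda^j\rho_r$. At time $t$ it lies in the cube of the label read. It has moved less than $1/\lambda$, so the two cubes coincide. ∎

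### 2.3 Runs with small errors follow the Tower of Hanoi

Call a noisy run *$j$-regular* on $[a,t]$ if there are distinct disks $D_0,\dots,D_{j-1}$ with the following properties on that interval.

* **(R1)** $D_i$ moves exactly at the times $r\equiv a+2^i\pmod{2^{i+1}}$, in direction $(-1)^i$. The moves of $D_0$ are the small steps.
* **(R2)** For $1\le i\le j$ and $r\equiv a\pmod{2^i}$, the disks $D_0,\dots,D_{i-1}$ lie in this order on top of one peg, which is not involved in step $r$.
* **(R3)** For $i<j-1$, the disk $D_i$ is not an end disk, and it lands on $D_{i+1}$ whenever it joins.
* **(R4)** If $r>a$ and $r\equiv a\pmod{2^j}$, the direction of step $r$ is the sign written on $D_{j-1}$ at time $r-2^{j-1}$.

By (R1) and (R2), only $D_0,\dots,D_{i-1}$ can lie above $D_i$.

**Lemma 2.** *Let $j\ge1$, $t-a_0\ge3\cdot2^j$, and $\sum_{a_0\le r<t}\rho_r<\lambda^{-j}$. For some $a\le a_0+3\cdot2^j$, one of the following holds on $[a,t]$.*

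1. *The run is $j$-regular.*
2. *For some $i<j$, the run is $i$-regular, $D_{i-1}$ is an end disk, and all steps $r>a$ with $r\equiv a\pmod{2^i}$ are idle.*

*Proof.* The control states are read correctly, so small and large steps alternate. Each large step avoids the peg just reached in the small step. Hence the run is $1$-regular from some $a\le a_0+2$.

Suppose it is $i$-regular from $a$, with $i<j$. Lemma 1 applies to $D_{i-1}$. If this is an end disk, (R4) gives the second alternative.

Otherwise $D_{i-1}$ alternately leaves and joins. Put $\delta=(-1)^{i-1}$. Take $r\equiv a\pmod{2^i}$ such that $D_{i-1}$ leaves at time $r-2^{i-1}$, say from peg $p-\delta$ to peg $p$. The first such $r$ is at most $a+2^{i+1}$. The following events are forced.

* At time $r$, by (R2) and (R4), the top disk $E$ of peg $p-\delta$ moves in direction $-\delta$ to peg $p+\delta$.
* At time $r+2^{i-1}$, the disk $D_{i-1}$ moves to $p+\delta$. By (R2) it lands directly on $E$. Meanwhile $E$ was covered by at most $i$ disks, so by Lemma 1 the copied sign is the one written on $E$ at time $r$.
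* At time $r+2^i$, the disks $D_0,\dots,D_{i-1},E$ lie on top of peg $p+\delta$. The step avoids that peg, and its direction is the copied sign.
* At time $r+3\cdot2^{i-1}$, the disk $D_{i-1}$ leaves $E$. Thus the pattern repeats from $r+2^{i+1}$ with the same disk $E$.

With $D_i=E$, the run is $(i+1)$-regular from $r+2^i\le a+3\cdot2^i$. Summing these delays proves the lemma. ∎

Let $b_t$ be the map of the command at step $t$, with $b_t=\mathrm{id}$ at large steps.

**Proposition 3.** *There is a constant $C$ with the following property. Every noisy run admits points $P_t\in\Omega_0$ such that $b_tP_t\in\Omega_0$ and*
$$\sum_{t<T}d(P_{t+1},b_tP_t)^\gamma\le C\Big(1+\sum_t\rho_t^2\Big).$$
*At a small step, $P_t\in\psi(\Omega_0)$, where $\psi$ is the digit read on the moving disk.*

*Proof.* Put $\rho_0=1$ and $\rho_r=0$ for $r<0$. For $j\ge1$, call $t$ *$j$-good* if
$$\sum_{t-2^{j+4}\le r<t}\rho_r<\lambda^{-j-1}.$$
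This condition becomes stronger as $j$ grows, and it forces $t-2^{j+4}\ge1$. Let $j(t)$ be the largest such $j$, or $0$ if there is none.

If $t$ is $j$-good, apply Lemma 2 with $j+1$. Keep the disks $D_0,\dots,D_{j-1}$, stopping at the end disk in the second alternative. Each kept disk $D_i$ is the only disk that moves exactly twice in any $2^{i+2}$ consecutive steps of $[t-2^{j+3},t]$. Consequently the lists for different $j$ are compatible, and the lists at $t$ and $t+1$ agree when both times are $j$-good.

Let $\psi_0,\psi_1,\dots$ be the digits last written on the kept disks before step $t$, and put $P_t^j=\psi_0\psi_1\cdots(o)$. If $j(t)\ge1$, set $P_t=P_t^{j(t)}$. If $j(t)=0$, set $P_t=\psi(o)$ at a small step and $P_t=o$ at a large step. Since $b_t\psi$ is a digit at a small step, $b_tP_t\in\Omega_0$.

Let $j=\min(j(t),j(t+1))$, and suppose $j\ge1$. By Lemma 1, step $t$ reads the kept digits correctly. Its command replaces $\psi_0$ by $b_t\psi_0$. By (R2) and (R3), a carry that changes a kept digit occurs between some $D_i$ and $D_{i+1}$. If both disks are kept, the composition is unchanged. Otherwise the only kept digit affected is $\psi_{j-1}$. Therefore
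$$d(P_{t+1}^j,b_tP_t^j)\le\nu^{j-1}\operatorname{diam}\Omega_0.$$
Restoring the deeper digits moves each point by at most $\nu^j\operatorname{diam}\Omega_0$. Thus $d(P_{t+1},b_tP_t)\le C\nu^j$, and this also holds for $j=0$.

A time with $j(t)=j$ is not $(j+1)$-good. By Cauchy–Schwarz,
$$1\le\lambda^{2j+4}\,2^{j+5}\sum_{t-2^{j+5}\le r<t}\rho_r^2.$$
Each $r$ belongs to at most $2^{j+5}$ of these windows. Hence there are at most $C(4\lambda^2)^j\sum_{r\ge0}\rho_r^2$ such times. The series $\sum_j(4\lambda^2\nu^\gamma)^j$ converges by (1). ∎

### 2.4 Producing exact runs

Suppose $\mathcal D=\{bb'b''\psi:b,b',b''\in\mathcal B,\ \psi\in\mathcal D_0\}$, where $\mathcal B$ and $\mathcal D_0$ are finite sets of maps and $\mathrm{id}\in\mathcal B$. A *cascade* of height $J$, $1\le J\le\infty$, consists of sequences $b_n^i\in\mathcal B$ and $\psi_n^i\in\mathcal D_0$, $n\ge0$, such that
$$b^i_{2n+1}\,b^i_{2n}\,\psi^i_n=\psi^i_{n+1}\,b^{i+1}_n\qquad(0\le i<J).\tag{3}$$
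If $J<\infty$, we also require that the constant map $o$ belongs to $\mathcal D_0$ and that every $b_n^J$ fixes $o$.

**Lemma 4.** *A sequence of commands whose maps form the row $b^0$ of a cascade is executed by an exact run.*

*Suppose also that $J<\infty$, that the commands have a period $T$ divisible by $3\cdot2^J$, and that $b^i$ and $\psi^i$ have periods $T/2^i$ and $T/2^{i+1}$. Then the run is eventually periodic with period $2T$.*

*Proof.* Put disks $D_i$, $i<J$, in order on top of peg $0$, with digits $\psi_0^i$ and flags *leave*. If $J<\infty$, put an end disk $D_J$ with constant digit $o$ beneath them. Start in state $(0,*)$ at time $1$. We call this the *standard start*.

Regard time $0$ as an idle step. The induction in Lemma 2 then works with $a=0$ at every level, since each $D_i$ with $i<J$ first leaves the disk placed beneath it. Thus $D_i$ joins $D_{i+1}$ at the times congruent to $3\cdot2^i$ modulo $2^{i+2}$. Between consecutive joins, $D_i$ has exactly two opportunities to receive a map. These are the small steps if $i=0$, and the joins of $D_{i-1}$ otherwise.

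Keep on $D_i$ the digit $\psi_n^i$, composed on the left with the maps received but not yet processed. At a join, if at least two maps are pending, apply (3) to the oldest two and compose the digit of $D_{i+1}$ on the left with $b_n^{i+1}$. This is a legal carry. At most three maps are ever pending, so all digits lie in $\mathcal D$.

By induction on $i$, eventually every join of $D_i$ passes on exactly one map. If $J<\infty$, the positions, flags and signs eventually have period $3\cdot2^{J+1}$. The assumed periods now give the last assertion. ∎

## 3. From the machine to a metric

Give each command a class $h\in\Gamma$ and a vector $v\in\{0,1\}^4$. Fix $0<\varepsilon\le1$. Let $(\pi_0,\pi)$ be a Lipschitz map from $\Omega$ to the Euclidean unit sphere of $\mathbb R\times\mathbb R^4$, invariant under the maps of all commands.

Let $\mathcal C=-\mathcal C$ be a bounded subset of $H^1(M;\mathbb R)$. Assume there are functions $U_c:\Omega\to\mathbb R$, $c\in\mathcal C$, that are $\gamma$-Hölder on $\Omega_0$ uniformly in $c$ and satisfy
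$$\langle c,h\rangle\le\varepsilon\pi_0(P)+\pi(P)\cdot v+U_c(bP)-U_c(P)\tag{4}$$
for every command $(b,h,v)$ and every $P\in\Omega$.

**Proposition 5.** *There are a $C^\infty$ metric on $M$ and a compact set $\mathcal H\subsetneq M$ with the following properties.*

**(a)** *Every closed curve $\zeta$ has length at least $\langle c,[\zeta]\rangle$ for all $c\in\mathcal C$.*

**(b)** *Let an exact run have commands $(b_n,h_n,v_n)_{n\ge0}$. Suppose $\xi\in[0,1]^4$ and all partial sums of $\xi-v_n$ lie in $[0,2]^4$. Put $s=(\varepsilon^2+|\xi|^2)^{1/2}$. Then $\sum_{n<T}h_n$ is represented by a closed curve in $\mathcal H$ of length $Ts+O(1)$. If the run is eventually periodic with $T$ commands per period, the sum of the $h_n$ over a period is represented by a closed curve in $\mathcal H$ of length exactly $Ts$.*

*Proof.* Set $h=0$ and $v=0$ for large steps. On $\mathbb R^4$ we use the Euclidean norm.

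**Step 1: a discrete inequality.** Consider a noisy run and arbitrary points $y_t\in[-3,3]^4$. Put
$$A_t=\big(\varepsilon^2/4+|y_{t+1}-y_t+v_t|^2\big)^{1/2},\qquad E=1+\sum_t\rho_t^2.$$
We claim that, for a constant $K$ independent of the run and of $c\in\mathcal C$,
$$\sum_t\langle c,h_t\rangle\le\sum_{t<T}A_t+KE.\tag{5}$$
Take the points $P_t$ of Proposition 3. That proposition gives $\sum_t(U_c(b_tP_t)-U_c(P_t))=O(E)$. It also shows that the sequence $(\pi_0,\pi)(P_t)$ has total variation $O(E)$. By Cauchy–Schwarz,
$$A_t\ge\tfrac\varepsilon2\pi_0(P_t)+\pi(P_t)\cdot v_t+\pi(P_t)\cdot(y_{t+1}-y_t).$$
The last terms sum to $O(E)$, by summation by parts. Small and large steps alternate except at $O(E)$ places. Hence the first terms sum to $\sum_{t\text{ small}}\varepsilon\pi_0(P_t)+O(E)$. Summing (4) over the small steps proves (5).

**Step 2: the handlebody.** Start with the block
$$[-1,2]^{\dim M-5}\times[-5,5]^4\times[-\tfrac14,\tfrac14],$$
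with coordinates $(x,y,\tau)$. For each instruction $i$, take the handle $B_i\times[-3,3]^4\times[0,1]$. Identify its points with $\tau\le\frac14$ with the same points of the block. For $\tau\ge\frac34$, identify $(x,y,\tau)$ with $(f_ix,\,y-v_i,\,\tau-1)$.

The result $\mathcal H$ is a ball with finitely many orientable $1$-handles. Embed it in $M$ so that the loop through handle $i$ represents $h_i$. To do this, embed the block in a chart, choose disjoint arcs in the required classes, and thicken them. Enlarging the boxes slightly extends the coordinates to a neighborhood of $\mathcal H$.

The gluings preserve $d\tau$, $dy$, and the splitting into $x$-, $y$- and $\tau$-directions. Choose a smooth metric $g^\perp$ on the $x$-directions, and put
$$\bar g=\frac{\varepsilon^2}{4}\,d\tau^2+|dy|^2+\Lambda^2g^\perp.$$
The constant $\Lambda$ is chosen next.

**Step 3: paths in $\mathcal H$.** The universal cover of $\mathcal H$ is a tree of blocks and handles. The middle section $\{\tau=\frac12\}$ of each handle separates it. Given a lifted path, list in order the sections that separate its endpoints. Record the first point $(x_t,y_t)$ at which the path meets each of them, and the instruction $i_t$ of that handle.

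Two consecutive sections adjoin a common block. Because the gluings are affine, the coordinates of that block extend to a developing map on the whole cover. Let $(\Delta x,\Delta y,\Delta\tau)$ be the developed displacement between the two recorded points. There are three cases.

* If both sections are crossed forwards, then $|\Delta x|=\rho_t\le1$, $\Delta y=y_{t+1}-y_t+v_t$, and $\Delta\tau=1$.
* If both are crossed backwards, the same holds with their order reversed.
* If the direction changes, the developed $x$-coordinates lie in two different boxes $B_i$, or in two different boxes $f_iB_i$. Thus $|\Delta x|$ is bounded below by a positive constant.

A subpath of length at most $K+15$ meets a number of handles bounded independently of $\Lambda$. So its length is at least
$$\big(\tfrac{\varepsilon^2}{4}|\Delta\tau|^2+|\Delta y|^2+\Lambda^2|\Delta x|^2/C\big)^{1/2},$$
with $C$ independent of $\Lambda$. Note that $A_t\le15$. For large $\Lambda$, every subpath between consecutive recorded points, short or long, therefore has length at least $A_t+K\rho_t^2$ in the first two cases and at least $K$ in the third. Fix such a $\Lambda$.

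Split the list of sections into maximal strings crossed in one direction. Each string, reversed if necessary, is a noisy run. Apply (5) with $c$ to the forward strings and with $-c$ to the backward ones. The changes of direction pay for all but one of the additive constants $K$. Hence
$$\sum_t\pm\langle c,h_t\rangle\le\text{length}+K.$$
Choose closed forms $\omega_c$ representing $c$ and depending linearly on $c$. The left side differs from $\int\omega_c$ by a bounded amount. So every path in $\mathcal H$ satisfies
$$\int\omega_c\le\operatorname{length}_{\bar g}+C_1.\tag{6}$$

**Step 4: the rest of $M$.** For (b), let $x$ follow the orbit of the exact run, and let $dy/d\tau=\xi/2$, starting at $y=0$. Then $y$ stays in $[-1,\frac52]^4$, and each pair of steps has length $s$. In the periodic case, the bounded partial sums of $\xi-v_n$ are periodic too, so the periodic orbit gives a closed curve. All these curves lie in a compact set $Z\subset\operatorname{int}\mathcal H$.

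Extend $\bar g$ to $M$. Choose a compact neighborhood $Z'\subset\operatorname{int}\mathcal H$ of $Z$, at distance $\delta>0$ from $\partial\mathcal H$. Choose $C_2\ge1$ bounding the norms of the $\omega_c$, $c\in\mathcal C$. Put $g=\varphi^2\bar g$, where $\varphi\ge1$ is smooth, equals $1$ on $Z$, and equals $C_2+C_1/\delta$ outside $Z'$. Then (b) holds.

Cut an arbitrary path alternately when it leaves $\operatorname{int}\mathcal H$ and when it next reaches $Z'$. The pieces in $\mathcal H$ satisfy (6). The other pieces satisfy $\int\omega_c\le\operatorname{length}_g$, with a margin of at least $C_1$ whenever they run from $\partial\mathcal H$ to $Z'$. Thus every path satisfies $\int\omega_c\le\operatorname{length}_g+C_1$. Applying this to the iterates of a closed curve proves (a). ∎

## 4. Proof of Theorem A

Assume $\Gamma\ne0$. A positive definite rational quadratic form is a sum of squares of rational linear forms. After rescaling, we may therefore write
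$$\|h\|_0^2=\sum_{i=1}^r\kappa_i(h)^2,\qquad \kappa_i\in\operatorname{Hom}(\Gamma,\mathbb Z).$$
Let $e_i\in\Gamma\otimes\mathbb Q$ be dual to $\kappa_i$ for this inner product. Then $\sum\kappa_i(h)e_i=h$, and $\sum\langle c,e_i\rangle^2$ is the square of the dual norm of $c$. Choose a finite set $F\ni0$ of representatives for $(\Gamma+\sum\mathbb Ze_i)/\Gamma$.

We shall construct a metric with minimal lengths $2\|h\|_0$; a final rescaling removes the factor $2$. Let $Q$ be a large multiple of $12$, and put $q=Q^2/2$.

### 4.1 The clock

Order the $q$ *letters* as $1,-1,3,-3,\dots,q-1,-(q-1)$. Let $\Theta$ be the set of finite words. Two distinct words are at distance $q^{-k}$, where $k$ is the length of their common prefix. Define the value of a word by
$$\langle\emptyset\rangle=\tfrac12,\qquad\langle d\theta\rangle=\frac{d+\langle\theta\rangle}{q}.$$
This is a $2$-Lipschitz function with rational values in $(-1,1)$.

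Define the successor map $S$ as follows. Put $S\emptyset=\emptyset$. If $d$ is not the last letter, $S(d\theta)$ replaces $d$ by the next letter. If $d$ is last, $S(d\theta)=1\,(S\theta)$. This map is an isometry, and it cyclically permutes the $N=q^j$ words of length $j$.

For $j\ge1$, the values of these words are $(D+\frac12)/N$, with $D$ odd and $|D|<N$. Hence the *prices* $1-|\langle\theta\rangle|$ are exactly
$$(l+\tfrac12)/N,\qquad0\le l<N.\tag{7}$$

For $u\ge0$ and $|x|\le1$, put $\chi_u(x)=\operatorname{sgn}(x)\mathbf 1_{|x|>u}$. For $u\in[0,1]$, put
$$p_u(x)=(|x|-u)_+-\tfrac12(1-u)^2,\qquad u^*=\operatorname{dist}(qu,2\mathbb Z+1).$$
For a positive letter $d$ and $x\ne\pm(qu-d)$,
$$\chi_u\Big(\frac{d+x}q\Big)+\chi_u\Big(\frac{-d+x}q\Big)=\chi_{|qu-d|}(x).$$
At most one of these pairs contributes a nonzero sum. Summing over the letters in their given order, we obtain
$$\sum_d\chi_u\Big(\frac{d+x}q\Big)=\chi_{u^*}(x),\quad\text{with all partial sums in }[-2,2].\tag{8}$$
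This holds for all but finitely many $x$, and for all rational $x$ if $u$ is irrational. The function $p_u$ has derivative $\chi_u$ and mean zero on $[-1,1]$. Integrating (8) therefore gives
$$\sum_dp_u\Big(\frac{d+x}q\Big)=\frac1q\,p_{u^*}(x).\tag{9}$$

**Lemma 6.** *There is a $\gamma$-Hölder function $(u,\theta)\mapsto G_u(\theta)$ on $[0,1]\times\Theta$ such that*
$$p_u(\langle\theta\rangle)\le G_u(S\theta)-G_u(\theta).$$

*Proof.* Set $G_u(\emptyset)=0$ and
$$G_u(d\theta)=\sum_{d'\text{ before }d}p_u(\langle d'\theta\rangle)+\frac1qG_{u^*}(\theta).$$
For the empty word the inequality says $p_u(\frac12)\le0$, which is true. For a word whose first letter is not last, it is an equality. For the remaining words it follows from (9) by induction on the length.

Unfolding the recursion writes $G$ as a sum over the positions $i$ in the word, the $i$-th term being zero for shorter words. That term is $O(q^{-i})$. It is also Lipschitz with a constant independent of $i$, because deleting a common first letter and replacing $u$ by $u^*$ each expand distances by at most $q$. At distance $\delta$, the variation of $G$ is thus at most $C\sum_i\min(q^{-i},\delta)\le C'\delta^\gamma$. ∎

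### 4.2 The digit system

Let
$$\Omega=\Theta\times[0,1]^4\times\mathbb R^4\times\mathbb R^4\times\mathbb R\times H_1(M;\mathbb R),$$
with points $(\theta,\xi,X,Y,z,W)$ and base point $o=(\emptyset,0,0,0,0,0)$. Here $z$ is the account from which prices are paid, and $X,Y,W$ hold rounding errors.

We use two kinds of maps, each fixing the coordinates not mentioned. The *clock map* $C[\sigma,m]$ is
$$\theta\mapsto S^\sigma\theta,\qquad z\mapsto z+m\langle\theta\rangle.$$
The *drift* $[\alpha,k,\beta,l,w,\eta]$ is
$$X\mapsto X+\alpha\xi-k,\quad Y\mapsto Y+\beta\xi-l,\quad z\mapsto z+\beta|\xi|^2-2l\cdot\xi+w,\quad W\mapsto W+\eta.$$
Drifts compose by adding their entries, and they commute with clock maps.

Put $R=6r+30$. Let $\mathcal B$ consist of the products of a clock map and a drift with
$$\sigma,\alpha,\beta\in\{0,1\},\quad k,l\in\{0,1\}^4,\quad m\in2\mathbb Z\cap[-2r,2r],$$
$$w\in(\mathbb Z\cap[-R,R])\cup\{-q^{-2}\},\quad\eta\in F-F.$$

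For a letter $d$, an integer $|\mu|\le4r$, and $e\in\{0,\dots,Q-1\}^4$, define
$$\Psi[d,\mu,e](\theta,\xi,X,Y,z,W)=\Big(d\theta,\ \frac{e+\xi}Q,\ \frac{2X}Q,\ \frac{2Y}Q,\ \frac{z+\mu\langle\theta\rangle}q,\ 0\Big).$$
Define $\Psi[\emptyset,e]$ by the same formula, with $\mu=0$ and with first coordinate constantly $\emptyset$. Let $\mathcal D_0$ consist of the constant map $o$ and all maps $g\Psi$, where $\Psi$ is one of these maps and $g$ is a drift with
$$\alpha,\beta\in\{0,1\},\quad k,l\in Q^{-1}\mathbb Z^4\cap[-2,2]^4,\quad w\in q^{-2}\mathbb Z\cap[-R,R],\quad\eta\in F.$$
Define $\mathcal D$ as in Section 2.4.

The size of $\mathcal B$ and the Lipschitz constants of all these clock maps and drifts are bounded independently of $Q$. Each $\Psi$ is $O(1/Q)$-Lipschitz. The numbers of choices for $d$, $e$, $(k,l)$ and $w$ are $O(Q^2)$, $O(Q^4)$, $O(Q^8)$ and $O(Q^4)$. So (2) holds. Fix $Q$ for which the system is tame.

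There are two kinds of commands.

* A *tick* is specified by $a\in\{-1,0,1\}^r$, $\varsigma=\pm1$, $k\in\{0,1\}^4$, and $\eta\in F-F$ such that $h=\sum a_ie_i-\eta\in\Gamma$. It has this class $h$, the vector $v=k$, and the map
$$C[1,-2\varsigma|a|_1]\circ[1,k,0,0,2|a|_1,\eta].$$
* A *rest* is specified by $l\in\{0,1\}^4$. It has $h=0$, $v=l$, and the map $[0,0,1,l,-q^{-2},0]$.

### 4.3 The lower bound

Put
$$\varepsilon=1/q,\qquad s=s(\xi)=(q^{-2}+|\xi|^2)^{1/2},\qquad(\pi_0,\pi)=(\varepsilon,\xi)/s.$$
No command changes $\xi$. Let $c$ have dual norm $1$, and put $c_i=\langle c,e_i\rangle$ and $u_i=(1-s|c_i|)_+$. For $A\ge0$ and $|x|\le1$,
$$2(A-1+|x|)_+\le A^2+2p_{(1-A)_+}(x).$$
Indeed, this is an equality for $A\le1$, and the difference is $(A-1)^2$ for $A>1$.

Write $\Delta$ for the change caused by a command, and $x=\langle\theta\rangle$. A tick has $\Delta z=2|a|_1(1-\varsigma x)\ge2|a|_1(1-|x|)$. By Lemma 6,
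$$2s\sum_ia_ic_i-\Delta z\le2\sum_i(s|c_i|-1+|x|)_+\le s^2+2\sum_i\Delta G_{u_i}.$$
For a tick we also have $s^2=q^{-2}+\xi\cdot v+\xi\cdot\Delta X$. For a rest,
$$0=q^{-2}+\xi\cdot v+\Delta z-\xi\cdot\Delta Y.$$
Hence every command satisfies (4) for the class $2c$, with
$$U_{2c}=\frac{z+2\sum_iG_{u_i}(\theta)+\xi\cdot(X-Y)}{s}-2\langle c,W\rangle.$$
These functions are uniformly $\gamma$-Hölder on bounded sets. Proposition 5 provides a metric in which **every closed curve of class $h$ has length at least $2\|h\|_0$**.

### 4.4 Halving a cycle

To attain this bound we need periodic cascades. A *cycle* of length $T$ is a sequence $b_0,\dots,b_{T-1}\in\mathcal B$ with points $P_{n+1}=b_nP_n$ such that
$$P_T=P_0=(1^j,\xi,0,0,0,0),\qquad j\ge0,\quad\xi\in[0,1)^4,$$
where $1^j$ is the word of $j$ ones, and such that the following hold.

* **(C1)** Every $P_n$ has $X,Y\in[0,1)^4$, $|z|\le2r+9$, and $W\in F$.
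* **(C2)** $\sum\alpha_n=\sum\beta_n=T/2$, and $\sum w_n\in q^{-1}\mathbb Z$.
* **(C3)** There are irrational $u_1,\dots,u_r\in(0,1)$ such that $m_n=-2\sigma_n\sum_i\chi_{u_i}(\langle\theta_n\rangle)$ for all $n$.

**Lemma 7.** *If $4\mid T$, there is a cycle $(b_n')$ of length $T/2$, with parameters $j'=(j-1)_+$ and $\xi'=Q\xi-\lfloor Q\xi\rfloor$, and there are $\psi_n\in\mathcal D_0$, such that*
$$b_{2n+1}b_{2n}\psi_n=\psi_{n+1}b_n',\qquad\psi_{T/2}=\psi_0.$$
*The new cycle has $w_n'\in\mathbb Z$, $z_n'\in[0,1)$ and $\eta_n'=0$. If $j=0$, it also has $m_n'=0$.*

*Proof.* Put $e=\lfloor Q\xi\rfloor$. Write $b_n=C_ng_n$, with $C_n$ a clock map and $g_n$ a drift. Let $Z_w$ denote translation of $z$ by $w$.

*The clock maps.* Suppose $j\ge1$, and let $d_n$ be the first letter of $\theta_n$. Call $n$ a *wrap* if $\sigma_n=1$ and $d_n$ is the last letter. Let $\mu_n$ be the sum of the $m_i$, $i<n$, after the last wrap before $n$, or from the start if there is none.

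The tail of the word is constant between wraps. By (8) and (C3), $|\mu_n|\le4r$. At a wrap with tail $\theta'$, they give
$$\mu_n+m_n=-2\sum_i\chi_{u_i^*}(\langle\theta'\rangle).\tag{10}$$
Put $\Psi_n=\Psi[d_n,\mu_n,e]$ and $t_n=m_nd_n/q$. Direct substitution gives
$$C_n\Psi_n=\begin{cases}Z_{t_n}\Psi_{n+1}\,C[1,\mu_n+m_n]&\text{at a wrap},\\ Z_{t_n}\Psi_{n+1}&\text{otherwise.}\end{cases}$$
If $j=0$, put $\Psi_n=\Psi[\emptyset,e]$ and $t_n=m_n/2$, and declare that there are no wraps. The same formula holds.

At most one of $2n,2n+1$ is a wrap. Let $C_n'$ be the clock map produced by that wrap, or the identity if there is none.

*The drifts.* Another substitution gives $\Psi_ng=\Phi(g)\Psi_n$ for every drift $g$, where
$$\Phi[\alpha,k,\beta,l,w,\eta]=\Big[2\alpha,\ \frac{2(\alpha e+k)}Q,\ 2\beta,\ \frac{2(\beta e+l)}Q,\ \frac{\beta|e|^2+2l\cdot e+w}q,\ 0\Big].$$
Define $\alpha_n'\in\{0,1\}$ by $\sum_{i<n}\alpha_i'=\lfloor\frac12\sum_{i<2n}\alpha_i\rfloor$, and define $\beta_n'$ likewise. Put $\eta_n'=0$.

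Starting from $P_0'=(1^{j'},\xi',0,0,0,0)$, choose integer entries $k_n',l_n',w_n'$ successively so that $P_{n+1}'=C_n'g_n'P_n'$ has $X,Y\in[0,1)^4$ and $z\in[0,1)$. Then $k_n',l_n'\in\{0,1\}^4$ and $|w_n'|\le2r+13$. Hence $b_n'=C_n'g_n'\in\mathcal B$.

*The digits.* In additive notation for drifts, put
$$\hat g_n=\sum_{i<2n}(g_i+Z_{t_i})-\sum_{i<n}\Phi(g_i'),\qquad\psi_n=\hat g_n\Psi_{2n}.$$
The two substitution formulas give $b_{2n+1}b_{2n}\psi_n=\psi_{n+1}b_n'$. By induction, $P_{2n}=\psi_n(P_n')$.

The entries of $\hat g_n$ satisfy $\alpha,\beta\in\{0,1\}$, $k,l\in(2/Q)\mathbb Z^4$, and $w\in q^{-2}\mathbb Z$. Reading $P_{2n}=\psi_n(P_n')$ coordinate by coordinate gives $k,l\in[-2,2]^4$, $\eta\in F$, and
$$|w|\le(2r+9)+4+16+(1+4r)=R.$$
Thus $\psi_n\in\mathcal D_0$.

*Closing up.* The word returns to $1^j$, so $\Psi_T=\Psi_0$. Since $T/2$ is even, $\hat g_{T/2}$ has $\alpha=\beta=0$. Now read $P_T=\psi_{T/2}(P'_{T/2})$.

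The $X$-coordinate says $0=2X'/Q-k$. So $X'$ is an integer vector in $[0,1)^4$, and $X'=k=0$. Likewise $Y'=l=0$. The $z$-coordinate then says $0=z'/q+w$. Here $w\in q^{-1}\mathbb Z$ by (C2), so $z'=w=0$. Finally $\eta=0$.

Thus $\psi_{T/2}=\psi_0$ and $P_{T/2}'=P_0'$. The new cycle satisfies (C1) and (C2) by construction, and (C3) by (10). ∎

### 4.5 The closed geodesics

Let $0\ne h\in\Gamma$. Choose $j\ge1$ with $q^{j-1}\le\|h\|_0\le q^j$, and put $N=q^j$. The integer $\|h\|_0^2-q^{2j-2}$ is nonnegative, hence a sum of four squares. So there is $\xi\in N^{-1}\mathbb Z^4\cap[0,1)^4$ such that $s=s(\xi)$ satisfies
$$Ns=\|h\|_0.$$

Starting at $(1^j,\xi,0,0,0,0)$, we execute $N$ ticks and $N$ rests. We always choose $k,l,\eta$ to keep $X,Y\in[0,1)^4$ and $W\in F$.

By (7), there are irrational $u_i\in(0,1)$ such that exactly $|\kappa_i(h)|$ words of length $j$ have $|\langle\theta\rangle|>u_i$. At each tick take
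$$a_i=\operatorname{sgn}(\kappa_i(h))\,\mathbf 1_{|\langle\theta\rangle|>u_i},\qquad\varsigma=\operatorname{sgn}\langle\theta\rangle.$$
This buys direction $i$ at the $|\kappa_i(h)|$ lowest prices, and it gives (C3). Each tick adds between $0$ and $2r$ to $z$. By (7), all the ticks together add
$$\sum_i\kappa_i(h)^2/N=Ns^2.$$

Each rest subtracts $s^2\le1$ from $z-2\xi\cdot Y$. Order the commands as follows: tick if ticks remain and $z-2\xi\cdot Y\le0$, and otherwise rest. This rule never calls for an extra rest, because the quantity is nonpositive once all $N$ rests are used. It keeps $z-2\xi\cdot Y$ in $[-1,2r]$, which gives (C1).

At the end, $X=Y=0$ because $N\xi\in\mathbb Z^4$. Hence $z=0$. Also $W=0$, because $\sum\kappa_i(h)e_i=h\in\Gamma$, and the classes of the commands sum to $h$. The entries $w_n$ sum to an integer minus $Nq^{-2}$, so (C2) holds. We have a cycle of length $T=2N$.

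Since $q/4$ is an integer divisible by $3$, Lemma 7 can be applied $J=2j$ times, and $3\cdot2^J$ divides $T$. The last cycle has empty word and $m_n=0$. It has $\xi=0$, because $Q^{2j}=2^jN$. All its points are therefore $o$.

Repeating these cycles periodically gives a cascade as in Lemma 4. The partial sums of $\xi-v_n$ equal $X+Y\in[0,2]^4$. By Proposition 5(b), the class $h$ is represented by a closed curve in $\mathcal H$ of length
$$Ts=2Ns=2\|h\|_0.$$
This matches the lower bound. Increasing the metric outside $\mathcal H$ preserves both the lower bound and these curves. In this way we can create nonzero curvature and arbitrarily large volume. On a torus, free homotopy classes are the same as integer homology classes. Theorem A follows. ∎

## 5. Proof of Theorem B

Let $\mathcal O=\mathbb Z[\sqrt2]$, with Galois conjugation $u\mapsto\bar u$, and put $\omega=\sqrt2-1$. Let $\mu$ be a high even power of the unit $\omega$, so that $Q=\bar\mu=1/\mu$ is large. The pairs $(u,\bar u)$ form a lattice that meets every square of side $4$ parallel to the axes.

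Take $\Omega=\mathbb R$. Let $\mathcal B$ consist of the translations by $u\in\mathcal O$ with $|u|,|\bar u|\le5$. Let $\mathcal D_0$ consist of the maps $\theta\mapsto d+\mu\theta$, with $d\in\mathcal O$, $|d|\le3$ and $|\bar d|\le2Q$. Then $|\mathcal D|=O(Q)$ and $\nu=1/Q$, so the system is tame.

Suppose $\theta_n\in\mathcal O\cap[-2,2]$ and the translations by $\theta_{n+1}-\theta_n$ lie in $\mathcal B$. Choose $\theta_n'\in\mathcal O\cap[-2,2]$ with $|\bar\theta_n'-\bar\theta_{2n}/Q|\le2$. Then $d_n=\theta_{2n}-\mu\theta_n'$ defines an element of $\mathcal D_0$. The differences $\theta_{n+1}'-\theta_n'$ have size at most $4$, and their conjugates have size at most $4+10/Q\le5$. Relation (3) holds. Iterating produces a cascade of infinite height. This applies in particular when $\theta_n$ is the fractional part of $n\omega$.

Let $e_1,e_2,\dots$ be a basis of $\Gamma$, with dual basis $e_i^*$. For $k,a_i\in\{0,1\}$, introduce the command
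$$\theta\mapsto\theta+\omega-k,\qquad h=e_1+ke_2+\sum_{i\ge3}a_ie_i,\qquad v=0.$$
Take $\varepsilon=1$ and $(\pi_0,\pi)=(1,0)$. The classes $c_t=e_1^*+t(e_2^*-\omega e_1^*)$, $|t|\le1$, satisfy $\langle c_t,h\rangle=1-t\Delta\theta$. Thus (4) holds for $\pm c_t$, with $U=\mp t\theta$. For the metric of Proposition 5, each $c_t$ has dual stable norm at most $1$.

Choose $\omega_i\in(0,1)$ so that
$$h_\infty=e_1+\omega e_2+\sum_{i\ge3}\omega_ie_i$$
is totally irrational. By Lemma 4, there is an exact run in which $k$ has average $\omega$ and each $a_i$ has average $\omega_i$. Proposition 5(b), with $\xi=0$, shows that $h_\infty$ has stable norm at most $1$. But $\langle c_t,h_\infty\rangle=1$ for every $t$. So all the distinct functionals $c_t$ support the unit ball at $h_\infty$. ∎

## 6. Proof of Theorem C

We recall the definitions for a Tonelli Lagrangian with critical value $0$; see [FFR]. Let $\mathfrak h_T(x,y)$ be the least action from $x$ to $y$ in time $T$. The Peierls barrier $\mathfrak h=\liminf_{T\to\infty}\mathfrak h_T$ is continuous and satisfies the triangle inequality. The quotient Aubry set is the metric quotient of $\{x:\mathfrak h(x,x)=0\}$ for the pseudometric $\mathfrak h(x,y)+\mathfrak h(y,x)$.

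Take $\Omega=[0,2]$, the digits $\theta\mapsto(a+\theta)/Q$ for $a=0,\dots,Q$, and one command, with $b=\mathrm{id}$, $h=0$ and $v=0$. This system is tame for large integers $Q$. The replacements $(a,0)\leftrightarrow(a-1,Q)$ are carries.

Construct $\mathcal H$ and $Z$ as in Section 3. Extend $\partial_\tau$ to a smooth vector field $V$ on $M$. Choose a smooth function $F\ge0$ with zero set $Z$, and any Riemannian metric. Define
$$L(x,\dot x)=\tfrac12|\dot x-V(x)|^2+F(x).$$
Exact runs give infinite flow lines of zero action, so the critical value is $0$. The barrier vanishes between any two $\omega$-limit points of such a flow line. Each exact run therefore determines one point of the quotient Aubry set.

For $\mathbf a\in\{0,\dots,Q\}^{\mathbb N}$, let $\Xi(\mathbf a)$ be the point determined by the run without carries from the standard start with digits $\mathbf a$. All other initial data are fixed. We use the following consequence of the affine model: if two runs have the same top $n$ labels on every peg at time $t$, and the same instructions on $[t-n,t+n]$, then their points at time $t$ are $O(2^{-n})$ apart.

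*The map $\Xi$ is continuous.* After step $t$, the disk $D_i$ lies on peg $(-1)^i\lfloor t/2^{i+1}+\frac12\rfloor$. Suppose $t\equiv(4^m-1)/3\pmod{3\cdot4^m}$. Then $D_{2i}$ lies on peg $2(m-1-i)+1$ for $i<m$. So each peg has at least $\lfloor m/3\rfloor$ of the first $2m$ disks on top, and only those disks are touched within $m/3-2$ steps of $t$. If two sequences agree in their first $2m$ digits, their flow lines are therefore $O(2^{-m/3})$ apart at arbitrarily large times. This gives continuity.

*A carry does not change $\Xi$.* Suppose $\mathbf a$ and $\mathbf a'$ differ by one carry. Perform that carry and its inverse alternately, at increasingly distant times. The $\omega$-limit set of this run meets those of the runs for $\mathbf a$ and $\mathbf a'$. Hence $\Xi(\mathbf a)=\Xi(\mathbf a')$.

Repeated carries turn $(\dots,a,0,0,\dots)$ into sequences converging to $(\dots,a-1,Q-1,Q-1,\dots)$. So $\Xi$ agrees on the two base-$Q$ expansions of a real number. It therefore induces a continuous map from $[0,1]$ to the quotient Aubry set.

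*The endpoints have different images.* Suppose they have the same image. In the two $\omega$-limit sets, choose points in the middle sections of small-step handles reading the digits $0$ and $Q-1$. There are then closed curves $\zeta$ through both points, with period at least $2$ and arbitrarily small action $\eta$.

Such a curve stays near $Z$, hence in $\mathcal H$. On time intervals of length at most $2$, its lifted $\tau$-coordinate increases by the elapsed time plus $O(\sqrt\eta)$. Traverse $\zeta$ $n$ times, and record the first passage through each successive half-integer value of $\tau$. This gives a noisy run. Each error $\rho_t$ is at most $C\int|\dot\zeta-V|$, taken over the corresponding time interval, whose length is at most $2$. So $\sum\rho_t^2\le Cn\eta$.

In each traversal, apart possibly from the first and last, Proposition 3 gives one point $P_t\le2/Q$ and another with $P_t\ge1-1/Q$. Since $x\mapsto x^\gamma$ is subadditive, the same proposition yields
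$$(n-2)(1-3/Q)^\gamma\le C(1+n\eta).$$
Letting $n\to\infty$ gives a contradiction when $\eta$ is small. The quotient Aubry set thus contains a nonconstant path, and hence an arc. ∎
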